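\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\ones}{\mathbf{1}}
\DeclareMathOperator{\STAB}{STAB}

\title[An Optimal Protocol for Chains versus Antichains]{An Optimal Deterministic Protocol\\ for Chains versus Antichains and Related Perfect Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the clique versus stable set problem, one player holds a clique of a known $n$-vertex graph, another holds a stable set, and they must decide whether the two sets meet. Yannakakis solved it with $O(\log^2 n)$ bits of deterministic communication, and this is optimal for general graphs. For comparability graphs, where the inputs are a chain and an antichain of a poset, certificates of logarithmic length have been known since his work, but no deterministic protocol of logarithmic cost was known. We determine the deterministic complexity of this case: it is $\Theta(\log n)$ for every poset. The same holds for every graph built by substitution from comparability graphs and their complements. One of our tools is a derandomization theorem for protocols in which both players draw public samples from private sets. As an application, we show that monotone formulas of logarithmic depth separate the paths of an acyclic digraph from its directed cuts.
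\end{abstract}

\maketitle

\section{Introduction}

The clique versus stable set problem connects communication complexity with polyhedral combinatorics. Yannakakis~\cite{Yan91} introduced it in his study of linear programming formulations of stable set polytopes, and Lov\'asz~\cite{Lov94} pursued the same connection. The problem has since been related to the Alon--Saks--Seymour conjecture and to constraint satisfaction~\cite{BLT14}. Yannakakis gave a protocol with $O(\log^2 n)$ bits for every graph on $n$ vertices. A sequence of lower bounds~\cite{Goos15,GPW18,BBGJK21}, recently completed by Pabbaraju~\cite{Pab26}, shows that this is optimal in general.

Let $G=(V,E)$ be a graph with $n\ge2$ vertices, known to two players. Alice receives a clique $K$ and Bob receives a stable set $S$, so that $|K\cap S|\le1$. Let $D(G)$ be the least number of bits that a deterministic protocol must exchange, in the worst case, to decide whether $K\cap S=\varnothing$. The $n$ inputs $(\{v\},\{v\})$ must have distinct transcripts, whence
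\begin{equation}\label{eq:known}
\log n\le D(G)=O(\log^2 n).
\end{equation}
If $G$ is perfect, then its stable set polytope is
\begin{equation*}
\STAB(G)=\Bigl\{x\in\mathbb{R}_+^V : \sum_{v\in K}x_v\le1\text{ for every clique }K\Bigr\},
\end{equation*}
and the players are computing the slack $1-|K\cap S|$ of an inequality at a vertex of this polytope. For this reason $\STAB(G)$ is a projection of a polytope with at most $2^{D(G)}+n$ facets~\cite{Yan91}, and it is of particular interest to know which perfect graphs have $D(G)=O(\log n)$. Such protocols are available, for instance, for claw-free perfect graphs~\cite{FFGT15} and for graphs with no induced copy of a fixed threshold graph; see~\cite{AF20}.

A basic case has remained open. The \emph{comparability graph} of a poset joins every two distinct comparable elements, so Alice holds a chain and Bob holds an antichain. Here disjointness has a short certificate: it is enough to name the two consecutive elements at which the chain leaves the down-set generated by the antichain. This yields an unambiguous nondeterministic protocol of cost $O(\log n)$ and a linear formulation of polynomial size~\cite{Yan91,Lov94,AF20}. The players must still \emph{find} the certificate. Binary search along the chain takes up to $\log n$ steps, and each step names an element with $\log n$ bits. We are not aware of a published deterministic bound for comparability graphs that improves on~\eqref{eq:known}.

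The usual recursion for such problems does not close this gap. Suppose that two disjoint sets of vertices are joined by all possible edges or by none. Then one player's set misses one of them, and it can be discarded at the cost of one bit. If such pairs of linear size exist in every induced subgraph, then $D(G)=O(\log n)$; this is the recursion used in~\cite{BLT14} for graphs with no long induced path or antipath. However, Fox~\cite{Fox06} constructed posets in which the smaller set of every such pair has $O(n/\log n)$ elements.

In this paper, we prove that
\begin{equation}\label{eq:main}
D(G)=\Theta(\log n)\qquad\text{for every comparability graph $G$ on $n\ge2$ vertices},
\end{equation}
with absolute constants. More precisely, we (1)~give a protocol of cost $O(\log n)$ that finds the common element of a chain and an antichain, if there is one, (2)~extend it to the graphs built by substitution from comparability graphs and their complements, and (3)~deduce that the path versus cut game of Karchmer and Wigderson~\cite{KW90} has logarithmic cost when the cut is directed. With arbitrary cuts, that game needs $\Omega(\log^2 n)$ bits.

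The main idea is that Alice does not name elements of her chain. She names \emph{pivots}, which are elements comparable with all of her chain outside a given interval of a linear extension. A pivot is cheap to name when there are many of them. When there are few, her chain is confined to a small set, although Bob does not know this set. We measure progress by two quantities: the size of a public set containing $K\cap S$, and the size of Alice's private set. If the ratio of these sizes is $2^t$, then $O(t)$ bits reduce one of them by a factor of $2^t$.

\subsection{Organization of the text}

Notation is fixed in Subsection~\ref{sec:notation}. In Section~\ref{sec:sampling}, we introduce protocols that may draw samples, and we show that sampling can be removed at a constant factor in cost and an additive logarithmic term. Section~\ref{sec:pivots} proves the two properties of pivots that we need. They are used in Section~\ref{sec:poset} to construct a sampling protocol for weighted posets. These results are combined in Section~\ref{sec:graphs}, whose Theorem~\ref{thm:main} contains~\eqref{eq:main}. Section~\ref{sec:dicuts} treats directed cuts, and the appendix recalls the relation between protocols and monotone formulas.

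\subsection{Notation}\label{sec:notation}

Logarithms are to base $2$, and all constants in $O(\cdot)$ are absolute. For a weight function $w$ and a set $U$, we write $w(U)\coloneqq\sum_{u\in U}w(u)$. The incidence vector of $U$ is $\ones_U$, and $\ones$ is the all-ones vector. We use the standard model of deterministic communication~\cite{KN97}. In particular, local computation is free and the output is determined by the transcript. An object is \emph{public} if it is determined by the transcript so far. To \emph{test} a public element $v$, each player sends one bit saying whether $v$ belongs to his or her set. A \emph{monotone formula} is a formula with AND and OR gates of fan-in two, whose leaves are variables.

\section{Sampling Protocols}\label{sec:sampling}

It will be convenient to let a player publish some member of a private set of density $2^{-\tau}$ at a charge of $\tau$ bits. In this section, we make this precise and show that such protocols can be simulated deterministically.

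A \emph{sampling protocol} is a finite rooted tree whose leaves are labelled with outputs. Each internal node $v$ is owned by one player and is of one of two kinds.
\begin{enumerate}[(i)]
\item A \emph{bit node} has two children, one of which is selected by the owner's input. Its charge is $1$.
\item A \emph{sampling node} has a probability distribution $\mu_v$ on its children and an integer charge $\tau_v\ge1$. Each input $x$ of the owner specifies a set $A_v(x)$ of children such that
\begin{equation}\label{eq:dense}
\mu_v\bigl(A_v(x)\bigr)\ge2^{-\tau_v}.
\end{equation}
\end{enumerate}
A \emph{run} on a pair of inputs is a path from the root to a leaf that moves to the selected child at each bit node, and to an arbitrary member of $A_v(x)$ at each sampling node. The protocol \emph{solves} a problem if every run on every pair of inputs ends in a correct output. The \emph{cost} of a path is the sum of the charges along it, and the cost of the protocol is the largest cost of a run.

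When describing a protocol, we need to verify~\eqref{eq:dense} only for inputs $x$ that have a run through $v$. For all other inputs, we let $A_v(x)$ be the set of all children.

The simulation below uses three known devices. A sample is communicated by its position in a public random list, as in the work of H\aa stad and Wigderson~\cite{HW07}. The number of random seeds is reduced by Newman's argument~\cite{New91}. Finally, we use the following theorem of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS83} and Valiant~\cite{Val84}:
\begin{equation}\label{eq:majority}
\text{for odd $m\ge3$, the majority of $m$ bits has a monotone formula of depth $O(\log m)$.}
\end{equation}
The main step is to define when a seed is good for one player without reference to the other player's input.

\begin{theorem}\label{thm:derandomize}
Let $n\ge2$ be an integer, and consider a problem in which each player has at most $2^n$ possible inputs. If it is solved by a sampling protocol of cost at most $C$, where $C$ is a positive integer, then it is solved by a deterministic protocol of cost $O(C+\log n)$.
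\end{theorem}

\begin{proof}
Turn every node that lies on no run into a leaf. Then every path from the root has cost at most $C$.

A \emph{seed} assigns to each sampling node $v$ an infinite sequence $z_{v,1},z_{v,2},\dotsc$ of children of $v$. In a random seed, all these terms are independent and $z_{v,j}$ has distribution $\mu_v$. Given a seed, the players simulate the protocol as follows. At a bit node, the owner sends the bit. At a sampling node $v$, the owner finds the least $j$ such that $z_{v,j}\in A_v(x)$ and writes
\begin{equation*}
j-1=(h-1)2^{\tau_v}+r,\qquad h\ge1,\quad 0\le r<2^{\tau_v}.
\end{equation*}
The owner sends $r$ with $\tau_v$ bits. Then $h$ is sent in Elias's prefix-free code, which consists of $\lfloor\log h\rfloor$ zeros followed by the binary expansion of $h$, and has length $\ell(h)\coloneqq2\lfloor\log h\rfloor+1$. Both players move to $z_{v,j}$. With probability one, $j$ exists for all $v$ and $x$, and we consider only such seeds. The simulation follows a run, so its output is correct.

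By~\eqref{eq:dense}, for each integer $i\ge0$ we have $\Pr[h>i]\le(1-2^{-\tau_v})^{i2^{\tau_v}}\le e^{-i}$. Since $4^{\ell(h)}\le4h^4$, there is an absolute positive integer $a$ such that
\begin{equation}\label{eq:moment}
\mathbb{E}\bigl[4^{\ell(h)}\bigr]\le\sum_{i\ge1}4i^4e^{-(i-1)}\le2^a.
\end{equation}
Set $B\coloneqq(a+2)C+2$. For an input $x$ of Alice and a string $\beta\in\{0,1\}^B$, consider the execution in which Alice acts on $x$ and Bob's messages are read from $\beta$. It stops at a leaf, or when $\beta$ has too few bits left to supply Bob's next message. Call a seed \emph{good for $x$} if Alice sends at most $B$ bits in this execution for every $\beta$. Define good seeds for Bob's inputs symmetrically. We claim that
\begin{equation}\label{eq:good}
\text{for each input of either player, a random seed is good with probability at least $3/4$.}
\end{equation}

Fix $x$ and $\beta$, and let $L$ be the sum of the lengths $\ell(h)$ at Alice's sampling nodes in the execution. She visits at most $C$ such nodes and sends at most $C+L$ bits. Whether the execution reaches a node depends only on the sequences at its proper ancestors. Hence~\eqref{eq:moment} holds at each visited node conditionally on the past, and $\mathbb{E}[4^L]\le2^{aC}$. By Markov's inequality and a union bound over $\beta$, the seed fails to be good for $x$ with probability at most
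\begin{equation*}
2^B\cdot2^{aC}\cdot4^{-(B-C)}=2^{(a+2)C-B}=\tfrac14.
\end{equation*}
The argument for Bob is the same, and~\eqref{eq:good} follows.

Next we show that
\begin{equation}\label{eq:both}
\text{if a seed is good for both inputs, then the simulation uses at most $2B$ bits.}
\end{equation}
Otherwise, consider the first message after which some player has sent more than $B$ bits in total, and suppose by symmetry that it is Alice's. Bob has sent at most $B$ bits before it. Extend these bits to a string $\beta\in\{0,1\}^B$. Then $\beta$ shows that the seed is not good for Alice's input, a contradiction.

Now draw $m\coloneqq8n+9$ independent seeds. By~\eqref{eq:good} and Hoeffding's inequality, a given input has at most $m/2$ good seeds with probability at most $e^{-m/8}$. There are at most $2^{n+1}$ inputs in all, and $2^{n+1}e^{-m/8}<1$. Thus we may fix a list of $m$ seeds such that more than half of them are good for each input.

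Each player can determine the set of positions in the list that are good for his or her own input. Call these sets $X$ and $Y$. The majority function accepts $\ones_X$ and rejects $\ones-\ones_Y$. By~\eqref{eq:majority} and Proposition~\ref{prop:KW}, the players can find a member of $X\cap Y$ with $O(\log m)$ bits. They then run the simulation with that seed, and~\eqref{eq:both} bounds the total cost by $2B+O(\log n)$.
\end{proof}

\section{Pivots}\label{sec:pivots}

In this section and the next, $(P,<)$ is a nonempty finite poset, Alice holds a chain $K$, and Bob holds an antichain $S$. Fix a linear extension $\prec$ of $<$. The words \emph{before}, \emph{after}, \emph{first} and \emph{last} always refer to $\prec$. An \emph{interval} is a nonempty set of consecutive elements in $\prec$.

The set of \emph{pivots} of an interval $J$ is
\begin{equation}\label{eq:pivots}
R(J)\coloneqq\{z\in J : z\text{ is comparable with every element of }K\setminus J\}.
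\end{equation}
This set is known to Alice, but it need not be public. Directly from the definition,
\begin{subequations}
\begin{gather}
K\cap J\subseteq R(J),\label{eq:contains}\\
R(J')\subseteq R(J)\quad\text{for every interval }J'\subseteq J.\label{eq:monotone}
\end{gather}
\end{subequations}
Since $\prec$ extends $<$, for $z\in R(J)$ and $k\in K$ we also have
\begin{equation}\label{eq:sides}
k<z\ \text{ if $k$ is before $J$},\qquad z<k\ \text{ if $k$ is after $J$}.
\end{equation}

A single pivot allows Bob to discard one side of $J$.

\begin{lemma}\label{lem:cut}
Let $z\in R(J)$. If no $s\in S$ satisfies $s<z$, then no element of $K\cap S$ is before $J$. Otherwise, no element of $K\cap S$ is after $J$.
\end{lemma}

\begin{proof}
The first statement follows from~\eqref{eq:sides}. For the second, let $s\in S$ satisfy $s<z$. If $v\in K\cap S$ is after $J$, then $s<z<v$ by~\eqref{eq:sides}, which is impossible in an antichain.
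\end{proof}

Two pivots describe a set that lies inside Alice's private set $R(J)$ and contains a prescribed part of her chain.

\begin{lemma}\label{lem:container}
Let $J_1,J_2\subseteq J$ be intervals such that all of $J_1$ is before $J_2$. Let $z_1\in R(J_1)$ and $z_2\in R(J_2)$, and set $Z\coloneqq\{u\in P : z_1<u<z_2\}$. Then $Z\subseteq R(J)$, and $Z$ contains every element of $K$ that is after $J_1$ and before $J_2$.
\end{lemma}

\begin{proof}
The second statement follows from~\eqref{eq:sides}. For the first, let $u\in Z$. Then $z_1\prec u\prec z_2$, so $u\in J$. If $k\in K$ is before $J$, then it is before $J_1$, so $k<z_1<u$. If $k\in K$ is after $J$, then $u<z_2<k$ in the same way. Hence $u\in R(J)$.
\end{proof}

\section{A Sampling Protocol for Chains and Antichains}\label{sec:poset}

We now construct the protocol. The elements of $P$ carry public positive integer weights $w$, and the protocol will finish sooner when the common element is heavy. Unit weights suffice for~\eqref{eq:main}; general weights are needed for substitution.

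A \emph{state} with \emph{parameters} $(p,q)$, where $p>q$ are public integers, consists of a public set $U\subseteq P$ and a public family $\Jcal$ of at most four intervals whose union contains $U$, such that
\begin{subequations}\label{eq:state}
\begin{gather}
K\cap S\subseteq U,\label{eq:state1}\\
w(U)\le2^p,\label{eq:state2}\\
w\bigl(R(J)\cap U\bigr)\le2^q\qquad\forall J\in\Jcal.\label{eq:state3}
\end{gather}
\end{subequations}
We allow $q$ to be negative. By~\eqref{eq:contains}, \eqref{eq:state1} and~\eqref{eq:state3}, in every state,
\begin{equation}\label{eq:lower}
\text{if $K\cap S=\{v\}$, then $w(v)\le2^q$.}
\end{equation}

Any public set containing $K\cap S$ can be turned into a state.

\begin{lemma}\label{lem:reset}
Suppose that a public set $U$ and a public integer $p$ satisfy~\eqref{eq:state1} and~\eqref{eq:state2}. With at most two bits, the players either determine $K\cap S$ or reach a state with parameters $(p,p-1)$.
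\end{lemma}

\begin{proof}
If $U=\varnothing$, then $K\cap S=\varnothing$. Otherwise, let $v\in U$ be the first element such that $w(\{u\in U : u\preceq v\})>w(U)/2$. The players test $v$, and they are done if $v\in K\cap S$. If not, they delete $v$ from $U$. Let $\Jcal$ consist of the set of elements before $v$ and the set of elements after $v$, omitting an empty one. Each of these meets $U$ in weight at most $2^{p-1}$.
\end{proof}

The next result is the main step. The number of intervals in a state remains bounded because Alice only probes her chain near their ends.

\begin{proposition}\label{prop:round}
From a state with parameters $(p,q)$, and with $t\coloneqq p-q$, there is a sampling protocol of cost at most $460t$ by which the players either determine $K\cap S$ or reach a state with parameters
\begin{equation}\label{eq:outcomes}
(p,q-t)\qquad\text{or}\qquad(q,q-1).
\end{equation}
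\end{proposition}

\begin{proof}
We may assume that $U\neq\varnothing$. Set $\eta\coloneqq2^{q-t}$, so that
\begin{equation}\label{eq:ratio}
w(U)\le2^{2t}\eta.
\end{equation}
Call an interval $J$ \emph{light} if $w(R(J)\cap U)\le\eta$, and \emph{heavy} otherwise. By~\eqref{eq:monotone}, every subinterval of a light interval is light.

\emph{Blocks.} We first partition $P$ into public intervals, called blocks, by scanning it in the order $\prec$. If the first remaining element is in $U$ and has weight greater than $\eta$, then it forms a \emph{singular} block by itself. Otherwise, the next block is the longest initial interval of the remaining elements that meets $U$ in weight at most $\eta$. Every block that is not singular is light. Any two consecutive blocks together meet $U$ in weight greater than $\eta$. By~\eqref{eq:ratio}, there are at most $2^{2t+1}$ blocks, so a block can be named with $2t+1$ bits.

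\emph{Segments.} Alice privately groups the blocks into consecutive intervals $I_1,\dotsc,I_L$, called segments. The next segment is always the shortest heavy union of initial remaining blocks. If there is no such union, then all remaining blocks form the last segment. Thus,
\begin{subequations}
\begin{gather}
I_1,\dotsc,I_{L-1}\text{ are heavy},\label{eq:heavy}\\
\text{deleting its last block from a segment leaves a light interval or the empty set.}\label{eq:light}
\end{gather}
\end{subequations}
Call $i\in\{1,\dotsc,L\}$ a \emph{border} if $i\in\{1,L\}$, or if $I_i$ contains the first or the last element of a member of $\Jcal$. Call $i$ \emph{marked} if it differs from some border by at most $2$. There are at most $10$ borders, and hence at most $50$ marked indices.

\emph{Messages.} Alice sends the number of marked indices. For each of them in increasing order, she names the first and the last block of the corresponding segment. This takes at most $6+50(4t+2)$ bits. The marked segments are now public, and so is whether two of them are adjacent.

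For each marked $i$ with $1<i<L$, Alice samples a pivot $z_i\in R(I_i)\cap U$ at a charge of $2t$. The public distribution gives probability $w(u)/w(U)$ to each $u\in U$. Condition~\eqref{eq:dense} holds by~\eqref{eq:heavy} and~\eqref{eq:ratio}. Bob replies with one bit: he labels $i$ \emph{left} if some $s\in S$ satisfies $s<z_i$, and \emph{right} otherwise. If $L\ge2$, we also label the index $1$ right and the index $L$ left. By Lemma~\ref{lem:cut}, no element of $K\cap S$ is before $I_i$ when $i$ is right, and none is after $I_i$ when $i$ is left.

If $L=1$, set $i\coloneqq j\coloneqq1$. Otherwise, the first marked index is right and the last one is left. So there are two consecutive marked indices $i<j$ such that $i$ is right and $j$ is left, and the players take the first such pair. In either case,
\begin{equation}\label{eq:located}
K\cap S\subseteq I_i\cup I_{i+1}\cup\dotsb\cup I_j.
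\end{equation}

\emph{Case 1: $j\le i+1$.} The players replace $U$ by $U\cap(I_i\cup I_j)$. By~\eqref{eq:light}, this set is covered by at most four public intervals: the last blocks of $I_i$ and $I_j$, and what remains of these segments without their last blocks. Each of these intervals is light, except possibly a last block that is singular. The players test the element of each such singular block, using at most four bits. If it lies in $K\cap S$, they are done. Otherwise, they delete it from $U$ and drop that block from the cover. The remaining intervals satisfy~\eqref{eq:state3} with $q-t$ in place of $q$, so the players have a state with parameters $(p,q-t)$.

\emph{Case 2: $j\ge i+2$.} The indices $i+1,\dotsc,j-1$ are not marked, so
\begin{equation}\label{eq:noborder}
\text{none of }i-1,i,\dotsc,j+1\text{ is a border}.
\end{equation}
Since $i$ and $j$ are marked, $i-2$ and $j+2$ must be borders. Hence $i-1$ and $j+1$ are marked and lie strictly between $1$ and $L$. In particular, the pivots $z_{i-1}$ and $z_{j+1}$ are public.

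Let $J\in\Jcal$ contain $z_{i-1}$, which is an element of $U$. The interval $I_{i-1}\cup\dotsb\cup I_{j+1}$ meets $J$. By~\eqref{eq:noborder}, it contains neither the first nor the last element of $J$, so it is contained in $J$. Set
\begin{equation*}
U'\coloneqq\{u\in U : z_{i-1}<u<z_{j+1}\}.
\end{equation*}
By Lemma~\ref{lem:container}, together with~\eqref{eq:state1} and~\eqref{eq:located},
\begin{equation*}
K\cap S\subseteq U'\subseteq R(J)\cap U.
\end{equation*}
The set $U'$ is public, and $w(U')\le2^q$ by~\eqref{eq:state3}. By Lemma~\ref{lem:reset}, two more bits either determine $K\cap S$ or give a state with parameters $(q,q-1)$.

The total cost is at most $6+50(4t+2)+50(2t+1)+4=300t+160\le460t$.
\end{proof}

Both outcomes in~\eqref{eq:outcomes} decrease $p+q$ by at least $t$, and this pays for the communication.

\begin{theorem}\label{thm:weighted}
There is an absolute constant $c$ with the following property. For every nonempty finite poset $P$ with positive integer weights $w$, there is a sampling protocol that determines the intersection of a chain $K$ and an antichain $S$, in which every run has cost at most
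\begin{equation}\label{eq:weighted}
\begin{cases}
c\bigl(1+\log(w(P)/w(v))\bigr)&\text{if }K\cap S=\{v\},\\
c\bigl(1+\log w(P)\bigr)&\text{if }K\cap S=\varnothing.
\end{cases}
\end{equation}
\end{theorem}

\begin{proof}
Set $p_0\coloneqq\lceil\log w(P)\rceil$. The players apply Lemma~\ref{lem:reset} to $U=P$ and $p=p_0$. Then they apply Proposition~\ref{prop:round} repeatedly, as long as $K\cap S$ is undetermined and $q\ge0$. Each application is called a round. If they reach a state with $q<0$, they output $\varnothing$, which is correct by~\eqref{eq:lower}. The process stops because $q$ decreases in every round.

Set $\lambda\coloneqq\log w(v)$ if $K\cap S=\{v\}$, and $\lambda\coloneqq0$ otherwise. By~\eqref{eq:lower} and the stopping rule, and because $p$ never increases, every round starts with
\begin{equation}\label{eq:range}
\lambda\le q<p\le p_0.
\end{equation}
A round with $t=p-q$ that is followed by another round decreases $p+q$ by $t$ or by $t+1$. By~\eqref{eq:range}, the values of $t$ in all rounds but the last add up to at most $2(p_0-\lambda)$. In the last round, $t\le p_0-\lambda$. The cost is therefore at most $2+1380(p_0-\lambda)$, which proves~\eqref{eq:weighted}.
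\end{proof}

\section{Comparability Graphs, Complements, and Substitution}\label{sec:graphs}

Theorems~\ref{thm:derandomize} and~\ref{thm:weighted}, with unit weights, already prove~\eqref{eq:main}. In this section, we obtain the same bound for a larger class, in which both players have to sample.

Let $\Gcal$ be the class of graphs obtained by repeated substitution from comparability graphs and their complements. Explicitly, $G=(V,E)$ is in $\Gcal$ if there is a rooted tree with leaf set $V$ that has the following properties. Write $V_x$ for the set of leaves in the subtree rooted at a node $x$. Each internal node $x$ carries a graph $Q_x$ on its children, and either $Q_x$ or its complement is a comparability graph. For distinct children $y,y'$ of $x$,
\begin{equation}\label{eq:substitution}
uu'\in E\iff yy'\text{ is an edge of }Q_x\qquad\forall u\in V_y,\ u'\in V_{y'}.
\end{equation}
Every graph in $\Gcal$ is perfect, since complementation and substitution preserve perfection~\cite{Lov72}. The extension complexity of stable set polytopes is known to behave well under substitution~\cite{HL19}. For deterministic protocols, the weights in Theorem~\ref{thm:weighted} make the costs telescope along the tree.

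\begin{theorem}\label{thm:main}
For every graph $G\in\Gcal$ on $n\ge2$ vertices, there is a deterministic protocol of cost $O(\log n)$ that determines the intersection of a clique $K$ and a stable set $S$. In particular, $D(G)=\Theta(\log n)$.
\end{theorem}

\begin{proof}
The lower bound is in~\eqref{eq:known}. By Theorem~\ref{thm:derandomize}, it suffices to give a sampling protocol of cost $O(\log n)$. The players maintain a public set $W\supseteq K\cap S$, starting with $W=V$. If $|W|\le1$, they finish with at most one test. Otherwise, they perform the following stage.

Let $x$ be a deepest node such that $|W\cap V_x|>|W|/2$, and set $M\coloneqq W\cap V_x$. Then $x$ is an internal node, and
\begin{equation}\label{eq:halves}
|M\cap V_y|\le|W|/2\qquad\text{for every child $y$ of $x$}.
\end{equation}
Each player says whether his or her set meets $M$. If one of the sets misses $M$, they replace $W$ by $W\setminus M$, which has fewer than $|W|/2$ elements, and the stage ends.

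Suppose that both sets meet $M$. Then
\begin{equation}\label{eq:module}
K\cap S\subseteq M.
\end{equation}
Indeed, a vertex of $K\cap S$ outside $M$ is outside $V_x$, so by~\eqref{eq:substitution} it is adjacent to all of $M$ or to none of $M$. The first is impossible because $S$ meets $M$, and the second is impossible because $K$ meets $M$.

Let $Q$ be the subgraph of $Q_x$ induced by the children $y$ with $w(y)\coloneqq|M\cap V_y|>0$. Set
\begin{equation*}
K'\coloneqq\{y : K\cap M\cap V_y\neq\varnothing\},\qquad S'\coloneqq\{y : S\cap M\cap V_y\neq\varnothing\}.
\end{equation*}
By~\eqref{eq:substitution}, $K'$ is a clique of $Q$ and $S'$ is a stable set of $Q$. Thus one of them is a chain and the other is an antichain of a public poset. The players determine $K'\cap S'$ by Theorem~\ref{thm:weighted}, exchanging roles if Bob holds the chain. If $K'\cap S'=\varnothing$, then $K\cap S=\varnothing$ by~\eqref{eq:module}, and they stop. If $K'\cap S'=\{y\}$, then $K\cap S\subseteq M\cap V_y$, and they replace $W$ by $M\cap V_y$.

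Consider a stage that replaces $W$ by a nonempty set $W'$. In both cases $|W'|\le|W|/2$, using~\eqref{eq:halves} in the second. By~\eqref{eq:weighted}, the stage costs at most
\begin{equation*}
2+c\bigl(1+\log(|W|/|W'|)\bigr)\le(2c+2)\log(|W|/|W'|).
\end{equation*}
These costs add up to at most $(2c+2)\log n$. There is at most one other stage, namely the last, and it costs at most $2+c(1+\log n)$.
\end{proof}

\section{Paths versus Directed Cuts}\label{sec:dicuts}

In the connectivity game of Karchmer and Wigderson~\cite{KW90}, Alice holds an $s$--$t$ path, Bob holds an $s$--$t$ cut, and they must find an edge of the path that crosses the cut. On $n$ vertices this requires $\Omega(\log^2 n)$ bits, even in layered acyclic digraphs; see also~\cite{GS95}. We show that the lower bound depends on the presence of arcs that cross the cut backwards.

Let $s$ and $t$ be distinct vertices of an acyclic digraph. A \emph{directed $s$--$t$ cut} is the set of arcs leaving a vertex set $X$ such that $s\in X$, $t\notin X$, and no arc enters $X$.

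\begin{corollary}\label{cor:dicut}
Consider an acyclic digraph with $m\ge2$ arcs that has a directed $s$--$t$ path and a directed $s$--$t$ cut.
\begin{enumerate}[(i)]
\item If Alice holds such a path and Bob holds such a cut, then they can find their common arc deterministically with $O(\log m)$ bits.
\item There is a monotone formula of depth $O(\log m)$, with one variable for each arc, that accepts every arc set containing a directed $s$--$t$ path and rejects every arc set disjoint from some directed $s$--$t$ cut.
\end{enumerate}
\end{corollary}

\begin{proof}
For arcs $e$ and $f$, write $e<f$ if there is a directed path, possibly of length zero, from the head of $e$ to the tail of $f$. This is a strict partial order because the digraph is acyclic. The arcs of a directed path form a chain. The arcs of a directed cut form an antichain: if $e<f$ both leave $X$, then a path from the head of $e$ to the tail of $f$ would enter $X$. Every directed $s$--$t$ path meets every directed $s$--$t$ cut, so (i) follows from Theorem~\ref{thm:main}. Part (ii) follows from (i), Proposition~\ref{prop:KW}, and the monotonicity of the formula.
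\end{proof}

In particular, binary search for the boundary of a down-set along a private chain costs only a constant multiple of what it costs to name one element.

\begin{corollary}
Let $P$ be a poset with $n\ge2$ elements. If Alice holds a chain $K$ and Bob holds a down-set $X$, then they can determine the largest element of $K\cap X$, or that this set is empty, with a deterministic protocol of cost $O(\log n)$.
\end{corollary}

\begin{proof}
Add a least element $s$ and a greatest element $t$ to $P$, and form the digraph with an arc $(u,v)$ whenever $u<v$. It has $O(n^2)$ arcs. The elements of $K\cup\{s,t\}$, in increasing order, form a directed path. No arc enters $X\cup\{s\}$, so the arcs leaving this set form a directed cut. The tail of the common arc is the largest element of $(K\cap X)\cup\{s\}$. Now apply Corollary~\ref{cor:dicut}.
\end{proof}

\section{Conclusion}

We have determined, up to a constant factor, the deterministic communication complexity of chains versus antichains in every poset. The bound extends to all graphs built by substitution from comparability graphs and their complements. The protocol accounts separately for a public set of candidates and for a smaller set known to one player, which lets it handle posets where the recursion on large complete or empty pairs is too slow. Our proof of Theorem~\ref{thm:derandomize} chooses its seeds by a probabilistic argument, and we make no claim about the players' running time. Theorem~\ref{thm:derandomize} applies to any communication problem, whereas Lemmas~\ref{lem:cut} and~\ref{lem:container} use transitivity. We do not resolve whether $D(G)=O(\log n)$ for all perfect graphs. A sampling protocol of logarithmic cost would suffice for this, and it would give linear formulations of polynomial size for their stable set polytopes.

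\appendix

\section{Protocols and Monotone Formulas}

We used the correspondence of Karchmer and Wigderson~\cite{KW90} in both directions, and once for a partial function. We include its short proof in the form needed here.

\begin{proposition}\label{prop:KW}
Let $\Xcal$ and $\Ycal$ be nonempty families of subsets of a finite set, such that every member of $\Xcal$ meets every member of $\Ycal$. For each integer $d\ge0$, the following are equivalent:
\begin{enumerate}[(i)]
\item there is a deterministic protocol of cost at most $d$ that, given $X\in\Xcal$ and $Y\in\Ycal$, outputs a member of $X\cap Y$;
\item there is a monotone formula of depth at most $d$ that accepts $\ones_X$ for all $X\in\Xcal$ and rejects $\ones-\ones_Y$ for all $Y\in\Ycal$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (ii). The players descend from the root of the formula, maintaining a subformula that accepts $\ones_X$ and rejects $\ones-\ones_Y$. At an OR gate, Alice names an input that accepts $\ones_X$. At an AND gate, Bob names an input that rejects $\ones-\ones_Y$. The variable they reach corresponds to a member of $X\cap Y$.

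Assume (i). Delete the nodes of the protocol tree that are never reached, and suppress the nodes left with one child. Replace Alice's nodes by OR gates, Bob's nodes by AND gates, and each leaf by the variable of its output. The inputs reaching a node form a product $\Xcal'\times\Ycal'$ of nonempty families. We claim that the subformula at this node accepts $\ones_X$ for all $X\in\Xcal'$ and rejects $\ones-\ones_Y$ for all $Y\in\Ycal'$. At a leaf, this holds because the output lies in all of these sets. At one of Alice's nodes, the children partition $\Xcal'$ and share $\Ycal'$, so the claim passes to their OR. Bob's nodes are symmetric, and the claim at the root is (ii).
\end{proof}

\end{document}
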